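\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\rsw}{\operatorname{rsw}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}

\title{Swan conductors of Brauer classes and\\
resolution of maximal orders on surfaces}
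\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove resolution of singularities for maximal orders on excellent surfaces
with algebraically closed residue fields, in every degree and every
characteristic. The key step is a formula which expresses the discriminant of
a maximal order by the Swan conductors of the multiples of its Brauer class.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\begin{para}
By a \emph{surface} we mean an integral excellent scheme $X$ such that the
local ring at every closed point has dimension two and an algebraically closed
residue field. Examples are algebraic surfaces over an algebraically closed
field $k$, proper flat curves over $W(k)$, and spectra of two-dimensional
complete local domains with residue field $k$. A \emph{regular model} of $X$
is a regular scheme proper and birational over $X$.

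Let $K$ be the function field of $X$ and let $\cB$ be a central simple
$K$-algebra. An $\cO_X$-order in $\cB$ is called \emph{regular} if its stalks
at the closed points have global dimension two. A maximal order on a regular
surface need not be regular. When the ramification of $\cB$ is tame, it is
known that this can be repaired by blowing up the surface. We show that the
same is true with arbitrary wild ramification.
\end{para}

\begin{thm}\label{main}
Let $X$ be a surface and let $\cB$ be a central simple algebra over its
function field. There is a regular model $X'$ of $X$ such that every maximal
$\cO_{X'}$-order in $\cB$ is regular. Moreover, $X'$ can be chosen so that
every regular model of $X'$ has the same property.
\end{thm}

\begin{para}
The proof uses the Swan conductor of a Brauer class, which Kato defined by cup
products with units \cite{K89}. For an abelian character, Kato and Saito
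proved that the conductor defined in this way coincides with a geometric one
\cite{KS}. For a Brauer class, the geometric invariant to be compared with it
is the discriminant $\disc(\Lambda)=\det(\Tr(e_ie_j))$ of a maximal order
$\Lambda$. Here $(e_i)$ is a local basis and $\Tr$ is the reduced trace.

For a prime divisor $C$ on a regular surface and $\beta\in\Br(K)$, let
$\Sw_C(\beta)$ be the Swan conductor of $\beta$ over the completion of $K$ at
$C$.
\end{para}

\begin{thm}\label{condisc}
Assume that $X$ is regular. Let $n$ be the degree of $\cB$, let $\alpha$ be
its Brauer class, and let $N\geq1$ be an integer with $N\alpha=0$. Let
$\Lambda$ be a maximal order in $\cB$, and let $e$ be its ramification index
at a prime divisor $C$. Then
\[
\ord_C\disc(\Lambda)=n^2\Bigl(1-\frac1e+\frac1N\sum_{j\in\Z/N}\Sw_C(j\alpha)\Bigr).
\]
\end{thm}

\begin{para}
Let $X$ be regular, let $D$ be a divisor with simple normal crossings, and let
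$\beta\in\Br(X\smallsetminus D)$. On a component $C$ of $D$ with
$\Sw_C(\beta)>0$, the refined Swan conductor of $\beta$ is a non-zero section
of an invertible sheaf. Following Kato, we say that $\beta$ is \emph{clean} if
none of these sections has a zero; see \ref{defm} and \ref{defclean}. When we
blow up a point of $D$, we replace $D$ by its reduced inverse image.
\end{para}

\begin{thm}\label{clean}
Any finite set of elements of $\Br(X\smallsetminus D)$ becomes clean after a
finite sequence of blow-ups at closed points of the divisor.
\end{thm}

\begin{para}
The closest earlier results are the following.
\begin{enumerate}
\item[(i)] For $\cB=K$, Theorem \ref{main} is Lipman's theorem \cite{Li},
which we use.
\item[(ii)] For algebraic surfaces in characteristic zero, Theorem \ref{main}
follows from the work of Artin and of Chan and Ingalls \cite{Ar,CI}. The case
of quaternion algebras goes back to Artin and Mumford \cite{AM}. These
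arguments describe the ramification by cyclic coverings of curves, and they
apply when the degree is invertible on $X$. A wildly ramified class has no
such description.
\item[(iii)] The analogue of Theorem \ref{clean} for abelian characters is due
to Kato \cite{K94}.
\item[(iv)] Relations between $\Sw$ and the ramification of a division algebra
over a complete discrete valuation field were studied by Yamazaki \cite{Ya}.
The equality of period and index in Theorem \ref{local} is a by-product for
which we claim no novelty; compare \cite{Zh}. For recent work on Kato's
filtration, see \cite{KM}.
\end{enumerate}
Our results are confined to dimension two and to algebraically closed residue
fields. In particular, we do not prove cleanliness in higher dimension. The
recent announcements on resolution in positive characteristic reported in
\cite{PS} concern commutative varieties, and we do not use them.
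\end{para}

\begin{para}
The method is to compute one discriminant in two ways. Let $x=0$ and $y=0$ be
the two branches of $D$ at a crossing point. The discriminant of $\Lambda$ is
a unit times a monomial in $x$ and $y$. The exponent of $y$ can be computed at
the generic point of $y=0$. It can also be computed along $x=0$, in a
two-dimensional local field, and then an additional term appears which
measures the singularity of $\Lambda$ (Proposition \ref{discr}). By a
conductor--discriminant formula for valuations of rank two (Theorem
\ref{local}), this term vanishes if all multiples of $\alpha$ are clean.

The invariant $\delta$ of Section 3 is Hyodo's depth of ramification
\cite{Hy}, carried over to division algebras. The use of a reciprocity law in
Lemma \ref{recip} and the plan of the proof of Theorem \ref{clean} follow
ideas of Kato \cite{K89,K94}.
\end{para}

\section{Review and complements on Swan conductors}

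\begin{para}\label{review}
For a field $E$, we write $H^q(E)=H^q(E,\Q/\Z(q-1))$, where the $p$-primary
part in characteristic $p$ is defined by logarithmic de Rham--Witt sheaves.
Thus $H^2(E)=\Br(E)$. We write $\{\beta,g\}\in H^3(E)$ for the product of
$\beta\in\Br(E)$ and $g\in E^\times$.

Let $E$ be a complete discrete valuation field with prime element $x$ and
residue field $F$. Assume that $F$ has characteristic $0$, or characteristic
$p$ with $[F:F^p]=p$. Then there is a residue map
$\partial\colon H^3(E)\to\Br(F)$, compatible with corestriction
\cite[\S1]{K86}. We use the following properties of the Swan conductor
\cite[\S\S5--6]{K89}. It is zero if $F$ has characteristic $0$, and otherwise
it depends only on the $p$-primary part of the class.
\begin{enumerate}
\item[(K1)] $\Sw(\beta)$ is unchanged by an extension of $E$ with ramification
index one and separable residue extension.
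\item[(K2)] If $\Sw(\beta)=0$ and $\Br(F)=0$, then $\beta=(\chi,x)$ for some
$\chi\in H^1(F)$. For a unit $u$ we have
$\partial\{\beta,u\}=\pm(\chi,\bar u)$.
\item[(K3)] If $a=\Sw(\beta)>0$, the refined Swan conductor is
$\rsw(\beta)=x^{-a}\otimes\omega$ for a non-zero $\omega\in\Omega^1_F$, and
\[
\partial\{\beta,1+x^at\}=\pm\,\iota(\bar t\omega)\qquad(t\in\cO_E).
\]
Here $\iota(f\,dg/g)$ is the Artin--Schreier symbol $[f,g)$. We have omitted
the factor $d\log x$ from the usual notation for $\rsw$. The element
$x^{-a}\otimes\omega$ does not depend on $x$.
\end{enumerate}
The formulas in (K2) and (K3) are compatible with the extensions in (K1).
\end{para}

\begin{para}\label{twodim}
From now on, a \emph{two-dimensional local field} is a complete discrete
valuation field $E$ whose residue field $F$ is a complete discrete valuation
field with algebraically closed residue field $k$. Let $p$ be the
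characteristic of $k$. If $p=0$, all $p$-primary parts are understood to be
zero. By Lang's theorem, $\Br(F)=0$. Let $w\colon E^\times\to\Gamma$ be the
valuation of rank two. If $x$ is a prime element of $E$ and $y$ lifts a prime
element of $F$, then $\Gamma=\Z w(x)\oplus\Z w(y)$, ordered
lexicographically.

Since $H^1(k)=0$, we enlarge the last residue field before taking cup
products. Let $k'$ be the perfect closure of $k(T)$. Choose an extension $E'$
of $E$ which is complete in the same two stages, has the same parameters $x$
and $y$, and has last residue field $k'$. Let $F'$ be its first residue field.
Composing the two residue maps, we obtain $\inv\colon H^3(E')\to H^1(k')$. For
$\beta\in\Br(E)$, define
\[
c_\beta\colon E'^\times\to H^1(k'),\qquad c_\beta(g)=\inv\{\beta,g\}.
\]

A finite separable extension $E_1/E$ is totally ramified for $w$, so that we
may take $E_1'=E_1\otimes_EE'$. The projection formula gives
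\begin{equation}\label{proj}
c_{\beta_{E_1}}=c_\beta\circ N_{E_1'/E'}.
\end{equation}
For the same reason, $c_\beta$ kills the norms from every finite separable
extension of $E'$ which splits $\beta$. We always extend $w$ to finite
extensions without renormalizing it, so that its values lie in
$\Gamma\otimes\Q$.

For $\gamma>0$, let $U^\gamma$ (resp.\ $U^{>\gamma}$) be the group of
$1+z\in E'$ with $w(z)\geq\gamma$ (resp.\ $w(z)>\gamma$).
\end{para}

\begin{lem}\label{rank2}
Let $\beta\in\Br(E)$.
\begin{enumerate}
\item[\rm 1.] If $\beta$ is $p$-primary and non-zero, there is a unique
positive element $\sw(\beta)$ of $\Gamma$ such that $c_\beta$ kills
$U^{>\sw(\beta)}$ and does not kill $U^{\sw(\beta)}$. Write
$\sw(\beta)=aw(x)+bw(y)$. Then $a=\Sw(\beta)$. If $a>0$, the form $\omega$ in
{\rm(K3)} is a unit times $y^{-b}dy/y$.
\item[\rm 2.] If $\beta$ is $p$-primary and $p\beta\neq0$, then
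$\sw(p\beta)<\sw(\beta)$.
\item[\rm 3.] If the order of $\beta$ is invertible in $k$, then $c_\beta$
kills $U^{>0}$. If $\tilde T\in E'$ lifts $T$, then $c_\beta(\tilde T)$ has
the same order as $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Assume that $a=\Sw(\beta)>0$. By (K3) and the Schmid--Witt formula,
$c_\beta(1+x^at)$ is, up to sign, the class of
$\operatorname{Res}(\bar t\omega)$ in $H^1(k',\Z/p)=k'/\{z^p-z\}$. Define $b$
by $\omega$ as in the statement. The residue is zero if $\ord(\bar t)>b$. It
takes every value in $k'$ as $\bar t$ runs through $y^b\cO_{F'}$, and the
class of $T$ is not zero.

If $\Sw(\beta)=0$, write $\beta=(\chi,x)$. Since $k$ is algebraically closed,
$\chi$ is wildly ramified. Let $b\geq1$ be its Swan conductor. By the analogue
of (K3) for characters \cite{K89}, the invariant of $(\chi,1+y^bt)$ is the
class of $\lambda\bar t$ for a fixed $\lambda\in k^\times$. Hence
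$\sw(\beta)=bw(y)$ by (K2).

2. The group $U^\gamma/U^{>\gamma}$ is killed by $p$.

3. The class $\beta$ is a multiple of a symbol $(x,y)_r$ with $r$ invertible
in $k$. The group $U^{>0}$ is $r$-divisible, and the invariant of
$\{x,y,\tilde T\}$ is, up to sign, the Kummer character of $T$, which has
order $r$.
\end{proof}

The proof shows that $\sw(\beta)$ does not depend on $E'$. We put $\sw(0)=0$,
and for an arbitrary $\beta$ we define $\sw(\beta)$ by its $p$-primary part.
This is unchanged by a finite extension $E_1/E$ of degree prime to $p$.
Indeed, the norm preserves the groups $U^{>\gamma}$ and is the $[E_1:E]$-th
power on $E'$, so (\ref{proj}) applies.

\section{On the depth of a division algebra}

\begin{para}
Let $E$ be a two-dimensional local field. Let $B$ be a division algebra of
finite dimension over $E$ whose centre is separable over $E$. The valuation
$w$ extends uniquely to $B$, with residue field $k$. Let $\Gamma_B$ be the
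value group. The equality $ef=\dim$ over complete discrete valuation fields,
applied twice, gives $[\Gamma_B:\Gamma]=\dim_EB$. If $B$ is central of degree
$n$, the reduced norm shows that $n\Gamma_B\subset\Gamma$, and hence
\begin{equation}\label{valgp}
\Gamma_B=\tfrac1n\Gamma .
\end{equation}
A family of elements whose values represent $\Gamma_B/\Gamma$ is a basis of
$B$, and the value of a linear combination is the least value of its terms. We
call such a basis \emph{adapted}. It is also an adapted basis of the division
algebra $B\otimes_EE'$.

Let $\Tr\colon B\to E$ be the reduced trace followed by the trace of the
centre. We define the \emph{depth}
\[
\delta(B/E)=\min_{b\neq0}\bigl(w(\Tr b)-w(b)\bigr)\ \geq0 .
\]
The minimum exists, since it can be computed on an adapted basis.
\end{para}

\begin{thm}\label{local}
Let $\Delta$ be a central division algebra of degree $n$ over $E$, with class
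$\alpha$. Then $\alpha$ has order $n$, and
\[
\delta(\Delta/E)=\frac1n\sum_{j\in\Z/n}\sw(j\alpha).
\]
\end{thm}

The proof is given in \ref{prooflocal}, after three lemmas.

\begin{lem}\label{depth}
Put $\delta=\delta(B/E)$.
\begin{enumerate}
\item[\rm 1.] For $b\neq 0$, we have $w(\Tr b)=w(b)+\delta$ if and only if
$w(b)+\delta\in\Gamma$.
\item[\rm 2.] If $E_1\supset E$ lies in the centre of $B$, then
$\delta=\delta(B/E_1)+\delta(E_1/E)$.
\item[\rm 3.] If $(b_i)$ and $(b'_i)$ are adapted bases, then
\[
w\bigl(\det(\Tr(b_ib'_j))\bigr)=\sum_iw(b_i)+\sum_jw(b'_j)+(\dim_EB)\,\delta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
1. The condition is clearly necessary. Let $b_0$ attain the minimum. If
$w(b)+\delta\in\Gamma$, then $w(b)-w(b_0)\in\Gamma$. Since $B$ and $E$ have
the same residue field, $b=cb_0+b'$ with $c\in E$ and $w(b')>w(b)$. The
equality follows.

2. The inequality $\geq$ is clear. An element attaining $\delta(B/E_1)$ can be
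multiplied by an element of $E_1$ so that its trace to $E_1$ attains
$\delta(E_1/E)$.

3. The entry $(i,j)$ has value at least $w(b_i)+w(b'_j)+\delta$. By 1, the
pairs for which equality holds form the graph of a permutation. The
corresponding term of the determinant has smaller value than all the others.
\end{proof}

\begin{lem}\label{degp}
Let $E_1/E$ be a cyclic extension of degree $p$, and let $\sigma$ generate its
Galois group. Put $d=\delta(E_1/E)$ and $s=pd/(p-1)$.
\begin{enumerate}
\item[\rm 1.] If $\beta\in\Br(E)$ is $p$-primary and $\sw(\beta)>s$, then
$\sw(\beta_{E_1})=\sw(\beta)-d$.
\item[\rm 2.] If $g\in E^\times$ and $w(g)\notin p\Gamma_{E_1}$, the class
$\beta$ of the cyclic algebra $(E_1/E,\sigma,g)$ is non-zero, and
$\sw(\beta)=s$.
\end{enumerate}
\end{lem}

\begin{proof}
In 2, the element $g$ is not a norm, so the cyclic algebra
$\bigoplus_{j=0}^{p-1} E_1v^j$, where $v^p=g$, is a division algebra. The
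products of the $v^j$ with an adapted basis of $E_1$ form an adapted basis,
and the trace vanishes on $E_1v^j$ for $j\neq0$. Hence its depth is $d$.

Let $B$ be either $E_1$ or this algebra, and let $b\in B\otimes_EE'$ with
$w(b)>0$. The (reduced) norm satisfies
\[
N(1+b)=1+\Tr b+\sum_{1<i<p}c_i(b)+N(b),
\]
where $c_i(b)$ is the $i$-th elementary symmetric function of the eigenvalues.
Newton's identities give $w(c_i(b))\geq iw(b)+d$ for $i<p$, and we have
$w(N(b))=pw(b)$. Therefore
\begin{align}
N(1+b)&\equiv1+\Tr b \pmod{U^{>w(b)+d}}&&\text{if }w(b)>d/(p-1),\label{high}\\
N(1+b)&\equiv1+N(b) \pmod{U^{>pw(b)}}&&\text{if }w(b)<d/(p-1).\label{low}
\end{align}
Every $z\in E'^\times$ is the trace of an element of value $w(z)-d$. If
$w(z)>s$, this value is greater than $d/(p-1)$.

1. Put $\gamma=\sw(\beta)$. By (\ref{high}), the norm from $E_1'$ maps
$U^{>\gamma-d}$ into $U^{>\gamma}$, and it maps $U^{\gamma-d}$ onto
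$U^\gamma/U^{>\gamma}$. We conclude by (\ref{proj}).

2. Put $\gamma=\sw(\beta)$ and suppose that $\gamma\neq s$. Every element of
$U^\gamma/U^{>\gamma}$ is the class of some reduced norm $N(1+b)$. If
$\gamma>s$, this follows from (\ref{high}). If $\gamma<s$, it follows from
(\ref{low}), because $\gamma/p\in\Gamma_B$ and $k'$ is perfect. After a small
change of $b$, we may assume that $b$ generates a separable maximal subfield.
This subfield splits $\beta$, so $c_\beta$ kills $N(1+b)$. Thus $c_\beta$
kills $U^\gamma$, a contradiction.
\end{proof}

\begin{lem}\label{wedge}
Let $\Delta$ be a central division algebra of degree $pr$ over $E$, with class
$\alpha$. Let $E_1\subset\Delta$ be a cyclic extension of $E$ of degree $p$,
let $\Delta_1$ be its centralizer, and let $v\in\Delta^\times$ induce a
generator $\sigma$ of its Galois group. Then
$g=\Nrd_{\Delta_1/E_1}(v^p)$ belongs to $E$, and $r\alpha$ is the class of
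$(E_1/E,\sigma,g)$. Moreover, $\Tr(\Delta_1v)=0$.
\end{lem}

\begin{proof}
Over a separable closure, write $\Delta=\End(V)$, and decompose
$V=\bigoplus V_\tau$ according to the $p$ embeddings $\tau$ of $E_1$. Each
$V_\tau$ has dimension $r$. The algebra $\Delta_1$ preserves the $V_\tau$ and
$v$ permutes them cyclically. This proves the last assertion.

The algebra $\End(\bigwedge^rV)$ descends to a central simple $E$-algebra
$\lambda^r\Delta$ of class $r\alpha$ \cite[\S3]{KMRT}. Let $\varepsilon_\tau$
be the projection onto the line $\bigwedge^rV_\tau$ for the induced
decomposition of $\bigwedge^rV$, and put $\varepsilon=\sum\varepsilon_\tau$.
The Galois group permutes the $\varepsilon_\tau$ as it permutes the $\tau$.
Hence $\varepsilon(\lambda^r\Delta)\varepsilon$ is an $E$-algebra of degree
$p$ and class $r\alpha$, and the span of the $\varepsilon_\tau$ descends to a
copy of $E_1$ in it. The element $\varepsilon\bigwedge^rv$ is defined over $E$
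and induces $\sigma$ on this copy. Its $p$-th power acts on
$\bigwedge^rV_\tau$ by $\det(v^p\mid V_\tau)=\tau(g)$. The lemma follows.
\end{proof}

\begin{para}\label{prooflocal}
We prove Theorem \ref{local}.

If $n$ is invertible in $k$, then $\Delta$ is a symbol algebra of order $n$,
and its depth is zero because $\Tr(1)=n$. In a tensor product of division
algebras of coprime degrees, the product of adapted bases is adapted, so that
the depths add. We may therefore assume that $n>1$ is a power of $p$. We argue
by induction on $n$.

Choose $b_0\in\Delta$ attaining the depth. This is an open condition, so we
may assume that $L=E(b_0)$ is a separable maximal subfield. An extension of
$E$ of degree prime to $p$ preserves the order of $\alpha$, the conductors and
the adapted bases of $\Delta$. After such an extension, the Galois closure of
$L/E$ has a $p$-group as its Galois group. Then $L$ contains a cyclic
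extension $E_1$ of $E$ of degree $p$. Let $\Delta_1$, $v$ and $g$ be as in
Lemma \ref{wedge}, and let $d$ and $s$ be as in Lemma \ref{degp}. The trace of
$\Delta$ restricts to that of $\Delta_1$, and $b_0\in\Delta_1$. By Lemma
\ref{depth}.2,
\begin{equation}\label{step}
\delta(\Delta/E)=\delta(\Delta_1/E)=\delta(\Delta_1/E_1)+d .
\end{equation}

\medskip\noindent
\textbf{Claim.} $w(g)\notin p\Gamma_{E_1}$.
\medskip

We have $w(g)=nw(v)$, and $p\Gamma_{E_1}=n\Gamma_{\Delta_1}$ by
(\ref{valgp}). If the claim were false, there would be $b\in\Delta_1$ with
$w(bv)=w(b_0)$. Then $\Tr(bv)\neq0$ by Lemma \ref{depth}.1, contrary to Lemma
\ref{wedge}. This proves the claim.

By the claim and Lemmas \ref{wedge} and \ref{degp}.2, the class $(n/p)\alpha$
is non-zero and has conductor $s$. Thus $\alpha$ has order $n$. The $p-1$
multiples of $\alpha$ of order $p$ have conductor $s$ and are split by $E_1$.
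The $n-p$ multiples of larger order have conductor greater than $s$ by Lemma
\ref{rank2}.2, and restriction to $E_1$ lowers each of these conductors by $d$
(Lemma \ref{degp}.1). The class of $\Delta_1$ is $\alpha_{E_1}$. By the
induction hypothesis,
\[
\sum_{j\in\Z/n}\sw(j\alpha)
=\sum_{j\in\Z/n}\sw(j\alpha_{E_1})+(n-p)d+(p-1)s
=n\,\delta(\Delta_1/E_1)+nd .
\]
Together with (\ref{step}), this proves the theorem. \qed
\end{para}

\section{Clean models of Brauer classes}

\begin{para}\label{defm}
Let $X$ be a regular surface, let $D$ be a divisor with simple normal
crossings, and let $\beta\in\Br(X\smallsetminus D)$. A closed point $P\in D$
is \emph{simple} if one component of $D$ passes through it, and it is a
\emph{crossing} otherwise. Let $A$ be the completion of $\cO_{X,P}$. Choose
regular parameters $x,y$ such that $D$ is defined by $x$ or by $xy$,
respectively.

The completion $E_x$ of $\Frac A$ at $(x)$ is a two-dimensional local field.
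We write $w_x$, $c^x_\beta$ and $\sw_x$ for the objects of Section 2 attached
to it. Let $C$ be the component $x=0$, and put $a=\Sw_C(\beta)$. By
excellence, the residue field of $E_x$ is separable over the function field of
$C$. By (K1), the integer $a$ is also the Swan conductor of $\beta$ over
$E_x$.

At a crossing, let $b$ be the Swan conductor along $y=0$. At a simple point,
put $b=-1$. We call $P$ \emph{trivial} if it is simple and $a=0$. If $P$ is
not trivial, we define an integer $m_x=m_P(C)$ by
\begin{equation}\label{m}
\sw_x(\beta)=a\,w_x(x)+(b-m_x)\,w_x(y).
\end{equation}
At a crossing, we define $E_y$ and $m_y$ by exchanging the two branches. Since
$\sw_x(\beta)\geq0$, we have
\begin{equation}\label{tamebound}
m_x\leq b\qquad\text{at a crossing with }a=0 .
\end{equation}
\end{para}

\begin{lem}\label{recip}\leavevmode
\begin{enumerate}
\item[\rm 1.] If $P$ is trivial, then $\beta$ vanishes in $\Br(E_x)$.
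Otherwise $m_x\geq0$.
\item[\rm 2.] At a crossing, $m_x=0$ if and only if $m_y=0$. In this case,
$\beta$ vanishes in $\Br(E_x)$ if and only if it vanishes in $\Br(E_y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A'$ be a complete regular local ring, flat over $A$, with regular
parameters $x,y$ and residue field $k'$. We use the completions of $\Frac A'$
as the fields $E'$ of \ref{twodim}. By Kato's reciprocity law
\cite[Proposition 1.7]{K86}, the composite of residue maps
\[
H^3(\Frac A')\longrightarrow
\bigoplus_{\operatorname{ht}\mathfrak p=1}\Br(\kappa(\mathfrak p))
\longrightarrow H^1(k')
\]
is zero. If $g\in A'^\times$, the residue of $\{\beta,g\}$ vanishes at every
prime where $\beta$ is unramified. Hence, on $A'^\times$,
\begin{equation}\label{law}
c^x_\beta=0\ \text{ at a simple point},\qquad
c^x_\beta+c^y_\beta=0\ \text{ at a crossing}.
\end{equation}
Apply this to a lift of $T$ and to the prime-to-$p$ part of $\beta$. By Lemma
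\ref{rank2}.3, this part vanishes over $E_x$ at a simple point, and it has the
same order over $E_x$ and $E_y$ at a crossing. So we may assume that $\beta$
is $p$-primary.

1. Suppose that $\sw_x(\beta)=aw_x(x)+b'w_x(y)$ is non-zero and that $b'>b$.
Then $b'\geq0$, and $c^x_\beta$ does not kill the subgroup $1+x^ay^{b'}A'$ of
$A'^\times$. At a crossing, $c^y_\beta$ kills this subgroup because $b'>b$. In
both cases this contradicts (\ref{law}). At a trivial point, it follows that
$\sw_x(\beta)=0$. At the other points, it follows that $m_x\geq0$ when
$\sw_x(\beta)\neq0$. When $\sw_x(\beta)=0$, such a point is a crossing and
$m_x=b\geq0$.

2. If $(a,b)=(0,0)$, then $m_x=m_y=0$ by 1 and (\ref{tamebound}). Otherwise,
by 1, we have $m_x=0$ if and only if $c^x_\beta$ does not kill $1+x^ay^bA'$.
By (\ref{law}), this condition is symmetric in $x$ and $y$. Finally, if
$m_x=m_y=0$, the vanishing of $\beta$ over either field is equivalent to
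$(a,b)=(0,0)$.
\end{proof}

\begin{para}\label{defclean}
We say that $\beta$ is \emph{clean at} $P$ if $P$ is trivial or $m_x=0$.

Put $S=\sum_C\Sw_C(\beta)\,C$. Let $C$ be a component with $\Sw_C(\beta)>0$.
It is an excellent regular curve of characteristic $p$ with perfect residue
fields at its closed points. Hence its Frobenius is finite of degree $p$, and
$\Omega^1_C$ is invertible. Let $\partial C$ be the set of crossings on $C$.
The refined Swan conductor is a non-zero rational section of
\begin{equation}\label{bundle}
\Omega^1_C(\log\partial C)\otimes\cO_X(S)|_C ,
\end{equation}
and by Lemma \ref{rank2}.1 its order at $P$ is $m_P(C)$. Thus our definition
agrees with the one in the introduction, and $\beta$ is clean outside a finite
set.
\end{para}

\begin{lem}\label{blow}
Let $Z$ be the exceptional curve of the blow-up of $P$, let $c=\Sw_Z(\beta)$,
and put $\mu=a+b-c$.
\begin{enumerate}
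\item[\rm 1.] If $c>0$, then $\sum_{Q\in Z}m_Q(Z)=\mu$.
\item[\rm 2.] Assume that $P$ is not trivial. Let $C$ be a component through
$P$, let $C'$ be its strict transform, and let $Q=C'\cap Z$. Then
$m_Q(C')=m_P(C)-\mu$, and $0\leq\mu\leq m_P(C)$.
\item[\rm 3.] If $\beta$ is clean at $P$, it is clean at every point of $Z$.
\item[\rm 4.] If $\beta$ is not clean at $P$, then $\mu\geq1$, unless $P$ is
simple, $a=1$ and $c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. We compute the degree of (\ref{bundle}) on $Z\cong\mathbf P^1$. It is
$-1+a-c$ if $P$ is simple, and it is $a+b-c$ if $P$ is a crossing.

2. Let $C$ be $x=0$. The two-dimensional local field of $C'$ at $Q$ is again
$E_x$, and $x/y$, $y$ are parameters at $Q$. We rewrite (\ref{m}) as
\[
\sw_x(\beta)=a\,w_x(x/y)+(a+b-m_x)\,w_x(y).
\]
This gives the equality, and $\mu\leq m_P(C)$ follows from Lemma
\ref{recip}.1. If $c>0$, then $\mu\geq0$ by 1. If $c=0$, then
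$\mu=a+b\geq0$.

3. If $P$ is trivial, then $\mu<0$. Hence $c=0$ by 1, and the assertion
follows from (\ref{tamebound}). Otherwise $\mu=0$ by 2. The crossings on $Z$
are then clean by 2, and its simple points are trivial or are clean by 1.

4. Suppose that $\mu=0$. If $c>0$, the point $Q$ of 2 is clean by 1, and then
$P$ is clean by 2. Hence $c=0$ and $a+b=0$. A crossing with $a=b=0$ is clean,
so $P$ is simple and $a=1$.
\end{proof}

\begin{para}
We prove Theorem \ref{clean}.

By Lemma \ref{blow}.3, it suffices to treat one class $\beta$. We blow up the
points which are not clean, and repeat. If this does not stop, K\"onig's lemma
gives an infinite sequence $P_0,P_1,\dots$ of points which are not clean, with
$P_{i+1}$ on the exceptional curve of $P_i$. Let $m(P_i)\geq1$ be the integer
$m_x$ at a simple point, and the smaller of $m_x$ and $m_y$ at a crossing. If
$P_{i+1}$ is simple, it is not trivial, and Lemma \ref{blow} gives
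\begin{equation}\label{mono}
m(P_{i+1})\leq\mu\leq m(P_i).
\end{equation}

\medskip\noindent
\textbf{Claim 1.} Infinitely many $P_i$ are crossings.
\medskip

At a simple point we have $c=a-1-\mu<a$. So the Swan conductor decreases
strictly along consecutive simple points.

\medskip\noindent
\textbf{Claim 2.} Infinitely many $P_i$ are simple. If $P_i$ is a crossing,
then $m(P_{i+1})\leq m(P_i)$.
\medskip

Let $P_i$ and $P_{i+1}$ be crossings, with $P_{i+1}$ on the strict transform
of $x=0$. The two integers at $P_{i+1}$ are $m_x-\mu$ and $m_{P_{i+1}}(Z)$.
The latter is at most $\mu$. This follows from Lemma \ref{blow}.1 if $c>0$,
and from (\ref{tamebound}) and $a\leq a+b=\mu$ if $c=0$. Hence the sum of the
two integers is at most $m_x<m_x+m_y$, and their minimum is at most
$\mu\leq m(P_i)$. Together with (\ref{mono}), this proves the claim.

\medskip\noindent
\textbf{Claim 3.} If $P_i$ is simple and $P_{i+1}$ is a crossing, then
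$m(P_{i+1})<m(P_i)$.
\medskip

This follows from Lemma \ref{blow}.2 if $\mu\geq1$. Otherwise, by Lemma
\ref{blow}.4, the two Swan conductors at $P_{i+1}$ are $1$ and $0$. When we
blow up a crossing with these conductors which is not clean, we get
$c=1-\mu\leq0$. All simple points of the exceptional curve are then trivial,
and the next point is again a crossing with conductors $1$ and $0$. This
continues indefinitely, contrary to Claim 2.

\medskip
Thus the sequence of positive integers $m(P_i)$ never increases, and it
decreases infinitely often. This is impossible. \qed
\end{para}

\section{Discriminants and regularity of maximal orders}

\begin{para}\label{principal}
An order over a complete discrete valuation ring is \emph{principal} if its
radical is generated by one element, both as a left ideal and as a right
ideal. Maximal orders are principal, and principal orders are hereditary
\cite[\S\S17--18, 39]{Re}. A principal order remains principal, with the same
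ramification index, under an extension with ramification index one and
separable residue extension. Indeed, the quotient by the radical remains
semisimple. A hereditary order in a division algebra is maximal. Hence a
maximal order remains maximal under such an extension if the index of the
algebra does not change.

Let $A$ be a complete regular local ring of dimension two with algebraically
closed residue field and regular parameters $x,y$. Put $E=E_x$ and $w=w_x$, so
that $\cO_F=A/(x)$. Let $\cB$ be a central simple algebra of degree $n$ over
$\Frac A$, with class $\alpha$. Let $\Lambda\subset\cB$ be an order which is
free over $A$, and assume that $\hat\Lambda=\Lambda\otimes_A\cO_E$ is
principal, with radical $J$.

Write $\cB\otimes E=\End_\Delta(V)$, where $\Delta$ is a division algebra of
degree $q$ and $V$ is a right $\Delta$-vector space. By (\ref{valgp}), there
are $\xi,\eta\in\Delta$ with $w(\xi)=w(x)/q$ and $w(\eta)=w(y)/q$. For the
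discrete valuation of $\Delta$, the element $\xi$ is prime. Let $\bar\Delta$
be the residue algebra for this valuation, and let
$O=\bigoplus_{h=0}^{q-1}\cO_F\bar\eta^h$ be the valuation ring of
$\bar\Delta$.

By the structure of hereditary orders \cite[Theorem 39.14]{Re}, there is a
strictly decreasing chain of lattices $(M_i)_{i\in\Z}$ in $V$, with
$M_{i+t}=M_i\xi$ for some $t\geq1$, such that
\[
J^j=\{u\mid uM_i\subset M_{i+j}\text{ for all }i\}\qquad(j\geq0).
\]
Since $J$ is principal, the $\bar\Delta$-spaces $V_i=M_i/M_{i+1}$ all have the
same dimension. The ramification index is $e=tq$, that is,
$J^e=x\hat\Lambda$. The quotient $J^j/J^{j+1}$ is the space of families of
$\bar\Delta$-linear maps $V_i\to V_{i+j}$ commuting with right multiplication
by $\xi$.
\end{para}

\begin{para}\label{graded}
Put $\Lambda_j=\Lambda\cap J^j$ and $G_j=\Lambda_j/\Lambda_{j+1}$. Then $G_j$
is an $\cO_F$-lattice in $J^j/J^{j+1}$. We have $\Lambda_{j+e}=x\Lambda_j$,
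because $\Lambda$ is free.

By a \emph{graded lattice} we mean a family of $O$-lattices $L_i\subset V_i$
with $L_{i+t}=L_i\xi$. Since $w(\xi^q)=w(x)$, it satisfies $L_{i+e}=xL_i$.
Starting from any graded lattice $L'$, put
\[
L_i=\sum_{j\geq0}G_jL'_{i-j}=\sum_{0\leq j<e}G_jL'_{i-j}.
\]
This is a graded lattice, and $G_jL_i\subset L_{i+j}$. Hence $G_j$ is
contained in the $\cO_F$-lattice
\[
H_j=\{u\in J^j/J^{j+1}\mid uL_i\subset L_{i+j}\text{ for all }i\}.
\]
We put $\ell=\sum_{0\leq j<e}\operatorname{length}_{\cO_F}(H_j/G_j)$.
\end{para}

\begin{prop}\label{discr}
We have
\[
w(\disc\Lambda)=n^2\Bigl(\bigl(1-\tfrac1e\bigr)w(x)+\bigl(1-\tfrac1q\bigr)w(y)
+\frac1q\sum_{j\in\Z/q}\sw_x(j\alpha)\Bigr)+2\ell\,w(y).
\]
\end{prop}

\begin{proof}
Lift $O$-bases of $L_0,\dots,L_{t-1}$ to a $\Delta$-basis $v_1,\dots,v_r$ of
$V$, where $r=n/q$. Let $i(f)$ be the index such that $v_f$ lifts an element
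of $L_{i(f)}$. For $z\in\Delta$, let $u_{fg}(z)$ be the endomorphism which
sends $v_g$ to $v_fz$ and the other basis vectors to zero. The element
$u_{fg}(\eta^h\xi^l)$ has degree $i(f)-i(g)+tl$ for the filtration by powers
of $J$.

Let $\mathcal U$ be the set of these elements with $0\leq h<q$ and with degree
in $[0,e)$. For fixed $(f,g)$, the exponent $l$ runs through $q$ consecutive
integers, so the elements $\eta^h\xi^l$ which occur form an adapted basis of
$\Delta$. The elements of $\mathcal U$ of degree $j$ lift an $\cO_F$-basis of
$H_j$.

The trace of $u_{fg}(z)u_{f'g'}(z')$ is $\Tr(zz')$ if $(f',g')=(g,f)$, and it
is zero otherwise. We apply Lemma \ref{depth}.3 to the $r^2$ blocks and obtain
\[
w(\disc\mathcal U)=2\sum_{\mathcal U}w(\eta^h\xi^l)+n^2\delta(\Delta/E).
\]
The average of $h$ over $\mathcal U$ is $(q-1)/2$. Each degree in $[0,e)$
occurs equally often, and the average of $i(f)-i(g)$ is zero. So the average
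of $l$ is $(e-1)/2t$. By Theorem \ref{local}, $w(\disc\mathcal U)$ is the
first term in the statement.

Now lift $\cO_F$-bases of $G_0,\dots,G_{e-1}$ to $\Lambda$. By Nakayama's
lemma, we obtain an $A$-basis of $\Lambda$. The matrix which expresses it in
terms of $\mathcal U$ lies in $GL_{n^2}(\cO_E)$. Modulo $x$ it is block
triangular, and its diagonal blocks are the matrices of the inclusions
$G_j\subset H_j$. Its determinant therefore has value $\ell\,w(y)$. The
proposition follows.
\end{proof}

\begin{lem}\label{regular}
If $\ell=0$, then $\Lambda$ has global dimension two. If in addition
$\hat\Lambda$ is maximal, then $\cB$ has index $q$.
\end{lem}

\begin{proof}
We have $G_j=H_j$ for all $j\geq0$. The $L_i$ are free $O$-modules of the same
rank, so there is an element of $H_1$ which maps each $L_i$ isomorphically
onto $L_{i+1}$. Multiplication by it, on either side, maps $H_j$ bijectively
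onto $H_{j+1}$. Lift it to $\Pi\in\Lambda_1$. Since $\Lambda$ is complete for
the filtration $(\Lambda_j)$, the element $\Pi$ is a non-zero-divisor and
$\Lambda_1=\Pi\Lambda=\Lambda\Pi$. It lies in the radical, because
$\Pi^e\in x\Lambda$. The quotient
\[
\Lambda/\Pi\Lambda=H_0=\prod_{i=0}^{t-1}\End_O(L_i)
\]
has global dimension one. By the change of rings theorem for a normal
non-zero-divisor in the radical \cite[7.3.7]{MR}, the order $\Lambda$ has
global dimension two.

If $\hat\Lambda$ is maximal, then $t=1$ and $H_0=M_r(O)$. The matrix units
lift to $\Lambda$, so the index of $\cB$ divides $n/r=q$. It is at least $q$,
which is the index over $E$.
\end{proof}

\begin{prop}\label{key}
Let $X$, $D$, $P$ and $A$ be as in \ref{defm}. Let
$\alpha\in\Br(X\smallsetminus D)$, and assume that all multiples of $\alpha$
are clean at $P$. Let $\Lambda$ be an order, free over $A$, in a central
simple $\Frac A$-algebra of class $\alpha$. Assume that $\Lambda$ is principal
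at $(x)$ and maximal at the other primes of height one. Then $\ell=0$.
\end{prop}

\begin{proof}
Outside $D$, the order $\Lambda$ is Azumaya in codimension one. So its
discriminant is a unit times a power of $x$ if $P$ is simple, and a unit times
a monomial in $x$ and $y$ if $P$ is a crossing. We compare the coefficients of
$w(y)$ in Proposition \ref{discr}. Recall that $\alpha$ has order $q$ over
$E_x$, by Theorem \ref{local}.

Let $P$ be simple. The coefficient on the left is zero. Each of the $q-1$
non-zero multiples of $\alpha$ over $E_x$ has positive Swan conductor, by
Lemma \ref{recip}.1. Being clean, it contributes $-1$ to the sum, by
(\ref{m}). Hence
\[
0=n^2\Bigl(1-\frac1q-\frac{q-1}q\Bigr)+2\ell=2\ell .
\]

Let $P$ be a crossing, and let $b_j$ be the Swan conductor of $j\alpha$ along
$y=0$. By Lemma \ref{recip}.2, the class $\alpha$ has order $q$ over $E_y$ as
well. By cleanliness and (\ref{m}), Proposition \ref{discr} gives
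\[
\ord_y\disc\Lambda=n^2\Bigl(1-\frac1q+\frac1q\sum_{j\in\Z/q}b_j\Bigr)+2\ell .
\]
Now we apply the same proposition with $x$ and $y$ exchanged, and read off the
coefficient of $w_y(y)$. Since $\Lambda$ is maximal at $(y)$, its ramification
index there is $q$. We obtain
\[
\ord_y\disc\Lambda=n^2\Bigl(1-\frac1q+\frac1q\sum_{j\in\Z/q}b_j\Bigr).
\]
Thus $\ell=0$.
\end{proof}

\begin{para}
We prove Theorems \ref{condisc} and \ref{main}.

A maximal order $\Lambda$ on a regular surface is reflexive, hence locally
free, and it is maximal at each point of codimension one \cite{AG}. Let $A$ be
the completed local ring at a closed point of a regular curve $x=0$. By
\ref{principal}, the order $\Lambda\otimes A$ is principal at $(x)$.

For Theorem \ref{condisc}, we may blow up until $C$ is regular, since the
statement concerns only its generic point. The formula is then the coefficient
of $w(x)$ in Proposition \ref{discr}, at any closed point of $C$.

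We turn to Theorem \ref{main}. Let $\alpha$ be the class of $\cB$. By
\cite{Li} and embedded resolution of curves, we may assume that $X$ is regular
and that $\alpha\in\Br(X\smallsetminus D)$ for a divisor $D$ with simple
normal crossings. By Theorem \ref{clean}, we may assume that all multiples of
$\alpha$ are clean. This is preserved by further blow-ups (Lemma
\ref{blow}.3).

\medskip\noindent
\textbf{Claim.} Let $Z$ be the exceptional curve of the blow-up of a point
$P\in D$, and let $Q\in Z$ be a crossing. Then a maximal order remains maximal
along $Z$ after completion at $Q$.
\medskip

Let $Q$ lie on the strict transform of $x=0$, and let $q$ be the order of
$\alpha$ over $E_x$. Apply Proposition \ref{key} and Lemma \ref{regular} to a
maximal order over the completed local ring $A$ at $P$. We see that $\alpha$
has index $q$ over $\Frac A$. The completion of $K$ at $Z$ contains $\Frac A$,
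so the index over this completion divides $q$. On the other hand, by Lemma
\ref{recip}.2 at $Q$, the class $\alpha$ has order $q$ over the
two-dimensional local field of $Z$ at $Q$. Hence the index does not change
when we pass to this field, and the claim follows from \ref{principal}.

Let $X'$ be obtained by blowing up every crossing of $D$ once. By the claim,
each crossing on $X'$ has a branch along which maximal orders remain maximal
after completion. The same holds on every regular model of $X'$, because such
a model is obtained by blowing up closed points.

Let $\Lambda$ be a maximal order on one of these models. Outside the divisor,
$\Lambda$ is Azumaya, hence regular. At a point of the divisor, its completion
satisfies the hypotheses of Proposition \ref{key}; at a crossing we take $y=0$
to be the branch just found. By Lemma \ref{regular}, the completion has global
dimension two. The global dimension of a finite algebra over a noetherian
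local ring is unchanged by completion. Hence $\Lambda$ is regular. \qed
\end{para}

\end{document}
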